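\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Cor]{Remark}

\def\Q{{\bf Q}} \def\Z{{\bf Z}} \def\C{{\bf C}}
\def\Qb{\overline{\bf Q}} \def\cO{{\mathcal O}}
\def\fp{{\mathfrak p}} \def\fP{{\mathfrak P}} \def\fa{{\mathfrak a}}
\def\End{\operatorname{End}} \def\Disc{\operatorname{Disc}}
\def\Gal{\operatorname{Gal}} \def\hF{h_{\rm Fal}}

\begin{document}

\title{Counting special points on curves in Hilbert modular varieties
  of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G10, 11G15, 11G18, 14F30}

\begin{abstract}
  Binyamini and Masser proved that the special points on certain
  non-compact curves in Hilbert modular varieties can be found
  effectively. Their method works in one ambient variety at a time and
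  gives no explicit bound.

  We bound the number of special points on an arbitrary non-special
  curve in an arbitrary Hilbert modular variety. The bound is almost
  linear in the Euler characteristic, and polynomial in the dimension,
  the root discriminant and the number of bad primes, with effective
  absolute constants. Pila-Wilkie counting is replaced by a study of
  the crystalline Frobenius. As an application we determine the special
  points on infinitely many curves: for every large prime $q$, the
  Jacobian of $y^2=C_q(x)+\lambda$, where $C_q$ is the Chebyshev
  polynomial, has complex multiplication only for $\lambda=0$.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns the number of special points on a curve in a Hilbert
modular variety. We prove a bound for this number which is polynomial
in the dimension, and we use it to list the special points on an
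infinite sequence of explicit curves.

\subsection{Effective Andr\'e-Oort and the size of the constants}

A curve $V$ in ${\mathcal A}_g$ which is not special has only finitely
many special points, that is, points with complex multiplication (CM).
This was proved in general by Tsimerman \cite{T}. The first effective
results of this kind, for curves in $\C^2$, are due to K\"uhne \cite{K}
and to Bilu, Masser and Zannier \cite{BMZ}. Binyamini and Masser
\cite{BM} then treated curves in Hilbert modular varieties under three
assumptions: $g$ is $2$ or odd, $V$ is not compact, and the generic
abelian variety on $V$ is simple.

The two obstacles to effectivity discussed in \cite{BM} have since been
removed. Binyamini \cite{Bi} made the point counting effective (see
also the survey \cite{Pi}), and Landau-Siegel zeros were excluded by
OpenAI \cite{O1,O2} (see also \cite{Ba,Gr}). Fowler \cite{Fo} has
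uniform effective results in $\C^n$. Moreover an effective Zilber-Pink
theorem for mixed Shimura varieties has just been announced in
\cite{O4}, a preprint which we know only by its title. We therefore
claim no novelty for the mere removal of the three assumptions.

Our concern is the size of the answer. The Andr\'e-Oort and Zilber-Pink
statements refer to a fixed ambient variety, and their effectivity does
not by itself limit the growth of the constants with $g$. Such control
is needed for many natural sequences of curves, in which $g$ tends to
infinity.

\subsection{Statement of the main result}

Let $F$ be a totally real field of degree $g\ge2$, and put
$\rho=|\Disc F|^{1/g}$. Let $\overline B$ be a smooth projective
geometrically connected curve over a number field $K$ of degree $D$,
and let $B=\overline B\setminus\Sigma$ with $\Sigma$ finite and possibly
empty. Let $A\to B$ be a non-isotrivial abelian scheme of relative
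dimension $g$ with an action of $\cO_F$, having bad semistable reduction
at each point of $\Sigma$. Put
\[
  \chi=2\,{\rm genus}(\overline B)-2+\#\Sigma(\Qb)\ \ge1 .
\]
Every curve $V$ over $\Qb$ in a Hilbert modular variety gives such a
family, after a finite cover and an isogeny. We call $B$ special if $V$
is, and we call $b\in B(\Qb)$ special if $A_b$ has CM. In that case
$\Delta(b)$ denotes the absolute value of the discriminant of the centre
of $\End(A_b)$, endomorphisms being taken over $\Qb$.

We also need the notion of a \emph{bad prime}, defined in
section~\ref{sec:good}. Roughly, a prime is bad if it is very small, or
ramified in $F$ or $K$, or if the family or its Picard-Fuchs equations
degenerate modulo that prime. If $B$ is not special then the bad primes
lie in a finite computable set. Let $s\ge1$ be any number such that, for
every $x\ge1$, at most $s+x^{1/3}$ of the primes up to $x$ are bad. For
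instance $s$ may be the number of bad primes.

\begin{Thm}\label{thm:main}
  There are effective absolute constants $c,\kappa$ such that, if $B$ is
  not special, then the number of special points of $B$ is at most
  \[
    c\,\chi\,\bigl(g\rho s\log(2D\chi)\bigr)^{\kappa}.
  \]
\end{Thm}

There is no assumption of parity, degeneration or simplicity. The main
theorem of \cite{BM} is contained in the following consequence.

\begin{Cor}\label{cor:eff}
  If $B$ is not special then every special point $b$ satisfies
  \[
    \log\Delta(b)\le c\,g\bigl(g^2+\log(D\chi\rho s)\bigr)
  \]
  with $c$ effective and absolute, and the special points can be found
  effectively.
\end{Cor}

For an example, let $q\ge5$ be prime and define the Chebyshev polynomial
$C_q$ by $C_q(w+w^{-1})=w^q+w^{-q}$. Tautz, Top and Verberkmoes
\cite{TTV} showed that the Jacobian of
\begin{equation}\label{eq:cheb}
  y^2=C_q(x)+\lambda \qquad(\lambda\ne\pm2)
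\end{equation}
has real multiplication by $\Z[2\cos(2\pi/q)]$. Here $g=(q-1)/2$. For
$\lambda=0$ the automorphism $(x,y)\mapsto(-x,\sqrt{-1}\,y)$ gives CM.

\begin{Cor}\label{cor:cheb}
  There is an effective absolute constant $q_0$ such that, for every
  prime $q\ge q_0$ and every complex $\lambda\ne0,\pm2$, the Jacobian of
  \eqref{eq:cheb} does not have CM. Consequently only finitely many
  $\lambda$ give CM for at least one prime $q\ge5$, and they can be
  found effectively.
\end{Cor}

This is a single finiteness statement about infinitely many Shimura
varieties, and its proof uses the dependence on $g$ in
Theorem~\ref{thm:main}.

\begin{Rem}
  The exponent $1$ of $\chi$ cannot be lowered. Start with a curve $B$
  having a special point, and pass to a geometric component of its cover
  of level $2^n$. Both $\chi$ and the number of special points are
  multiplied by the degree of the cover, while good primes stay good and
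  $\log D=O(\log\chi)$. One would like a bound $c(F)\chi$, with no
  reference to bad primes. We have not been able to prove or disprove
  this.
\end{Rem}

\subsection{Frobenius liftings and comparison to earlier results}

Our method belongs to the $p$-adic approach to Manin-Mumford. Raynaud
\cite{R} worked modulo $p^2$, and Buium \cite{Bu} turned this into an
explicit bound in terms of one good prime. Buium and Poonen \cite{BP}
applied such ideas to canonical lifts on modular curves, and Dogra and
Pandit \cite{DP} to Zilber-Pink in abelian varieties. Obstructions to
canonical lifts modulo $p^2$ go back to Dwork and Ogus \cite{DO}, and
canonical lifts were used towards Andr\'e-Oort by de Jong and Noot
\cite{JN} and by Moonen \cite{Moo}. The relation between Frobenius
liftings and second order equations in Lemma~\ref{lem:Xi} is in the
spirit of Mochizuki \cite{Moc}.

Canonical lifts are ordinary. To reach all special points through them
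one would need small split primes in arbitrary CM fields, the kind of
input for which Edixhoven \cite{E} assumed the generalized Riemann
hypothesis. The new point here is that on a curve with real
multiplication every reduction type can be handled, except the
superspecial one. It then suffices to find primes with prescribed
behaviour in a subfield of the \emph{fixed} field $F$, or in an
imaginary quadratic field. The use of primes with non-trivial Frobenius
orbits was suggested by Lawrence and Venkatesh \cite{LV}. The comparison
of a $p$-adic period with its Frobenius conjugate is also used, for a
different purpose, in \cite{O3}.

\subsection{Overview of the proof}

At a good prime $p$ we show that at most $(g+1)p\chi$ special points
with $p\nmid\Delta(b)$ have non-superspecial reduction
(Theorem~\ref{thm:local}). Their reductions are zeros of explicit
sections of line bundles, and each residue disc contains few of them.
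This step uses no analytic number theory.

We then show that every special point is caught in this way, at a
proportion at least $1/g$ of the places above some small prime. For this
the Galois orbit bound is needed only in logarithmic form, and this is
why its large constants do no harm. Here we rely on the zero-free
half-plane for Dirichlet $L$-functions from the preprint \cite{O2},
stated as (Z) below.

\subsection{Contents of this note}

Section~\ref{sec:bs} gives the Galois orbit bound.
Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main} and
Corollary~\ref{cor:eff} from the count at one prime, which is carried
out in section~\ref{sec:local}. Section~\ref{sec:cheb} proves
Corollary~\ref{cor:cheb}. From now on $c$ denotes an effective absolute
positive constant which may change at each occurrence, and implied
constants are of the same kind.

\section{Brauer-Siegel with explicit dependence on the dimension}
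\label{sec:bs}

We follow the strategy of \cite{T}, with the period theorem in place of
isogeny estimates. We write $\hF$ for the stable Faltings height, and
use four known results.

\begin{itemize}
\item[(Z)] No Dirichlet $L$-function has a zero with real part greater
  than $11/12$ \cite{O2}.
\item[(S)] If $E$ is a number field of degree $n>1$, a zero $w$ of
  $\zeta_E$ with $|1-w|\le(4\,n!\log|\Disc E|)^{-1}$ is a zero of the
  zeta function of a quadratic subfield \cite[Lemmas 3 and 8]{St}.
\item[(C)] Let $E$ be a CM field of degree $2n$, and let $\Lambda$ be
  the completed $L$-function of its quadratic character over the real
  subfield. The height of an abelian variety with CM by $\cO_E$ depends
  only on the CM type, and its mean over the $2^n$ types is
  $\frac12\Lambda'(1)/\Lambda(1)+O(n)$ \cite{AGHM,YZ}. Each of these
  heights is at least $-cn$ (Bost; see the appendix of \cite{GR}).
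\item[(P)] Let $(A_0,L)$ be a geometrically simple polarized abelian
  variety of dimension $n$ over a subfield of $\C$ of degree $d$. Every
  non-zero period $\varpi$ satisfies
  \[
    (\deg_LA_0)^{1/n}\le c\,n^{2n+9}d\,\|\varpi\|_L^2
    \max\bigl(1,\hF(A_0),\log(d\|\varpi\|_L^2)\bigr)
  \]
  \cite[Th\'eor\`eme 1.2]{GR}.
\end{itemize}

Let $b$ be special. The commutant $E$ of $F$ in $\End(A_b)\otimes\Q$ is
a CM quadratic extension of $F$, with a CM type $\Psi$. The centre $R_0$
of $\End(A_b)$ is an order in a CM subfield $E_0$ of $E$, and $\Psi$ is
induced from a primitive type $\Psi_0$ of $E_0$. We have $E=FE_0$, and
the real subfield $F_0$ of $E_0$ lies in $F$. This notation is kept
throughout.

\begin{Prop}\label{prop:galois}
  With $\Delta=\Delta(b)$ and $d=[K(b):\Q]$ we have
  \[
    \hF(A_b)\le e^{cg^2}(\log\Delta)^3,\qquad
    \log\Delta\le c\,g\,(g^2+\log d).
  \]
\end{Prop}

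\begin{proof}
  Put $n=[F_0:\Q]$ and $\eta=(12\,(2n)!\log\Delta)^{-1}$, and take
  $\Lambda$ for the field $E_0$. By (S) and (Z), every zero $w$ of
  $\Lambda$ has $|1-w|\ge\eta$, so that $|2-w|\le2|1-w|/\eta$. Hence
  \[
    \frac{\Lambda'(1)}{\Lambda(1)}=\sum_w{\rm Re}\,\frac1{1-w}
    \le\frac4{\eta^2}\sum_w{\rm Re}\,\frac1{2-w}
    =\frac4{\eta^2}\frac{\Lambda'(2)}{\Lambda(2)}
    \ll\frac{g+\log\Delta}{\eta^2}.
  \]
  By (C) the height attached to $(\cO_{E_0},\Psi_0)$ is at most
  $e^{cg^2}(\log\Delta)^3$. Put $A_0=\C^n/\Psi_0(R_0)$. Replacing a
  lattice by its $\cO_{E_0}$-span shows that each of $A_b$ and $A_0$ has
  an isogeny of degree at most $\Delta^g$ to a product of abelian
  varieties of type $(\cO_{E_0},\Psi_0)$. So both satisfy the first
  inequality.

  A basis of $H_1(A_b,\Z)$ is an element $a$ of $H_1(A_b^{2g},\Z)$. The
  sub-Hodge structure $E_0a$ meets this lattice in $R_0a$, so $A_0$ is
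  an abelian subvariety of $A_b^{2g}$. By \cite{Si}, $A_0$ together with
  any given polarization is therefore defined over a field of degree at
  most $e^{cg^2}d$.

  By Minkowski's second theorem, $\cO_{E_0}$ has $2n$ independent
  elements whose conjugates are at most $e^{cg}\Delta^{1/2}$ in absolute
  value. So for some $Y$ with $1\le Y\le e^{cg}\Delta^{1/2}$ there is a
  totally imaginary $\xi\in\cO_{E_0}$ with
  $Y\le{\rm Im}\,\psi(\xi)\le3Y$ for all $\psi\in\Psi_0$. Up to sign,
  ${\rm Tr}(\xi x\overline y)$ is the Riemann form of a polarization $L$
  of $A_0$. Its Pfaffian is at least $Y^n\Delta^{1/2}$, and the period
  $1$ has $\|1\|_L^2\le6nY$. Now (P) gives
  $\Delta^{1/2n}\le e^{cg^2}d^2(\log\Delta)^3$. Since
  $(\log\Delta)^3\le(12g)^3\Delta^{1/4g}$, the second inequality
  follows.
\end{proof}

\section{Reduction to counting at one prime}
\label{sec:reduction}

\subsection{Good primes}\label{sec:good}

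Let $H$ be the canonical extension to $\overline B$ of
$H^1_{\rm dR}(A/B)$, with its logarithmic connection $\nabla$. Over
$\Qb$ it is a sum of bundles $H_i$ of rank two and degree zero, indexed
by the embeddings $i$ of $F$. Each contains a Hodge line bundle
$\omega_i$, of degree $d_i$ say. The Kodaira-Spencer map
\[
  \theta_i\colon\omega_i\to(H_i/\omega_i)\otimes\Omega^1(\Sigma)
\]
is a section of a line bundle of degree $\chi-2d_i$.

The connected algebraic monodromy group $G$ is a non-trivial semisimple
$\Q$-subgroup of ${\rm Res}_{F/\Q}{\rm SL}_2$, normal in the derived
generic Mumford-Tate group \cite{A}. As Galois permutes the factors
${\rm SL}_2$ transitively, $G$ maps onto each of them. So each $H_i$ is
irreducible and $\theta_i\ne0$. Let $Z\subset B$ be the set of zeros of
the $\theta_i$, and let $m-1$ be the largest order of such a zero, with
$m=1$ if $Z$ is empty.

Differentiating with respect to a local coordinate $t$, a generator $e$
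of $\omega_i$ satisfies an equation $\nabla^2e+r_1\nabla e+r_0e=0$. The
function
\[
  Q_i=r_0-\tfrac12r_1'-\tfrac14r_1^2
\]
does not depend on $e$. It is half the Schwarzian derivative of a ratio
of periods of $e$, and $(Q_i-Q_j)\,dt^2$ does not depend on $t$. Suppose
that all the $Q_i$ are equal. Then the period ratios are M\"obius
transforms of each other, so $\dim G=3$. Such a group has finite index
in its normalizer in ${\rm SL}_2^g$, so it is the derived generic
Mumford-Tate group, and $B$ is special. We may therefore assume that
\emph{the $Q_i$ are not all equal}. This is our only use of the
hypothesis of Theorem~\ref{thm:main}.

For a prime $p$ put $W=W(\overline{\bf F}_p)$, with Frobenius $\sigma$.
We call $p$ \emph{good} if the following conditions hold, and \emph{bad}
otherwise.
\begin{itemize}
\item[(G1)] We have $p\ge5$, and $p$ is unramified in $F$ and $K$. For
  each embedding $K\to W[1/p]$ there is a smooth projective model of
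  $\overline B$ over $W$ on which the closure of $\Sigma\cup Z$ is
  \'etale, $A$ extends to a semi-abelian scheme which is abelian off the
  closure of $\Sigma$, and no $\theta_i$ vanishes identically modulo
  $p$.
\item[(G2)] On each of these models the $Q_i$ are not all congruent
  modulo $p$.
\item[(G3)] We have $p>4m^3$.
\end{itemize}
In (G2) the coordinate $t$ is taken to be \'etale at the generic point
of the special fibre, where the $Q_i$ are then integral by (G1).
Spreading out the equations of the family and of its connection gives a
computable finite set containing the bad primes.

An abelian variety over $\overline{\bf F}_p$ is \emph{superspecial} if
the kernel and the image of Frobenius on its $H^1_{\rm dR}$ coincide.
The following is proved in section~\ref{sec:local}.

\begin{Thm}\label{thm:local}
  Let $p$ be good, and fix an embedding $\iota\colon\Qb\to\Qb_p$. There
  are at most $(g+1)p\chi$ special points $b$ such that
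  $p\nmid\Delta(b)$ and the reduction of $A_b$ at $\iota$ is not
  superspecial.
\end{Thm}

\subsection{Choosing the prime}

Call a good prime $p\nmid\Delta(b)$ \emph{useful} for $b$ if either
$F_0\ne\Q$ and $p$ does not split completely in $F_0$, or $F_0=\Q$ and
$p$ splits in $E_0$.

\begin{Lem}\label{lem:useful}
  A prime $p$ is useful for at most $g(g+1)p\chi$ special points.
\end{Lem}

\begin{proof}
  Let $p$ be useful for $b$. The algebra $\cO_F\otimes R_0\otimes\Z_p$
  is \'etale. So $p$ is unramified in $E$, and $\End(A_b)\otimes\Z_p$
  contains $\cO_E\otimes\Z_p$. Fix $\iota$, and use it to let $\sigma$
  act on the embeddings $\psi$ of $E$. The crystalline $H^1$ of the
  reduction is the direct sum of eigenlines indexed by the $\psi$.
  Modulo $p$, the kernel of Frobenius is the sum over $\Psi$ and its
  image is the sum over $\sigma\overline\Psi$. Let $\epsilon$ be the
  function equal to $1$ on $\Psi$ and to $-1$ on $\overline\Psi$. We
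  conclude, for $\gamma\in\Gal(\Qb/\Q)$, that the reduction at
  $\iota\gamma$ is superspecial if and only if
  $\sigma\gamma\epsilon=-\gamma\epsilon$.

  The conjugates of $\epsilon$ span a space $U$ of dimension at most
  $g$. As $\Psi_0$ is primitive, they separate the embeddings of $E_0$.
  If $\sigma$ acted as $-1$ on $U$, it would therefore take each
  embedding of $E_0$ to its complex conjugate, and $p$ would not be
  useful. Choose a basis $\gamma_1\epsilon,\ldots,\gamma_r\epsilon$ of
  $U$. For every $\gamma$, one of the vectors $\gamma\gamma_j\epsilon$
  lies outside the $(-1)$-eigenspace of $\sigma$. Hence the reduction at
  $\iota\gamma$ is not superspecial for a set of $\gamma$ of Haar
  measure at least $1/g$. Now apply Theorem~\ref{thm:local} to
  $\iota\gamma$ and integrate over $\gamma$.
\end{proof}

\begin{Lem}\label{lem:supply}
  Every special point $b$ has a useful prime
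  $p\le c(\rho s\log\Delta(b))^{25}$.
\end{Lem}

\begin{proof}
  Write $\Delta=\Delta(b)$ and $P=c(\rho s\log\Delta)^{25}$ with $c$
  large. At most $s+P^{1/3}+2\log\Delta\le4P^{1/3}$ primes up to $P$ are
  bad or divide $\Delta$. We find more than this many with the required
  splitting.

  If $F_0=\Q$, let $\nu$ be the quadratic character of $E_0$. By (Z) and
  the explicit formula,
  $\sum_{p\le P}\nu(p)\log p\ll P^{11/12}\log^2(P\Delta)$. So the number
  of split primes up to $P$ is $\gg P/\log P$.

  If $n=[F_0:\Q]\ge2$ we use Gallagher's larger sieve \cite{Ga}.
  Minkowski's theorem gives a non-zero $\alpha\in\cO_{F_0}$ with one
  conjugate of absolute value less than $1$, and the others at most
  $|\Disc F_0|^{1/(2n-2)}\le\rho$. Thus $\alpha\notin\Q$. Consider the
  $J=\lfloor\sqrt P\rfloor^2$ distinct numbers $u+u'\alpha$ with
  integers $0\le u,u'<\sqrt J$. Modulo a prime ideal of norm $p$, at
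  least $J^2/p-J$ ordered pairs of distinct such numbers are congruent.
  Taking the norm of the product of all the differences gives
  \[
    \sum_{p\le P,\ p\ \text{split completely}}(J^2/p-J)\log p
    \le J^2\log(2\rho\sqrt P).
  \]
  By the estimates of Chebyshev and Mertens, the sum of $(\log p)/p$
  over the remaining primes up to $P$ is at least
  $\log(\sqrt P/\rho)-c$. If there are $r$ of them, this sum is at most
  $c+\log p_r$, where $p_r$ is the $r$th prime. So
  $r\gg\sqrt P/(\rho\log P)$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:eff}]
  Take a finite set of $N\ge1$ special points which is stable under
  $\Gal(\Qb/K)$. By Proposition~\ref{prop:galois} and
  Lemma~\ref{lem:supply}, each of them has a useful prime at most
  $P=c(\rho sg^3\log(2DN))^{25}$. Lemma~\ref{lem:useful} gives
  \[
    N\le g(g+1)P^2\chi\le c\,\chi\,(g^4\rho s\log(2DN))^{50}.
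  \]
  This implies $\log(2DN)\ll\log(2D\chi g\rho s)$. Substituting back
  proves the theorem, with $\kappa=250$.

  Proposition~\ref{prop:galois} now gives the stated bound for
  $\Delta(b)$, and an effective bound for $\hF(A_b)$. By \cite{Pa} the
  corresponding point of $V$ has effectively bounded degree and Weil
  height, so it lies in a computable finite list. The endomorphism
  estimates of \cite{MW} allow us to test each member of the list for
  CM.
\end{proof}

\section{Counting at one prime}
\label{sec:local}

We work on a model over $W$ as in (G1), and normalize the valuation by
$v(p)=1$. \emph{The lemmas of this section assume only} (G1). The
indices $i$ are now the embeddings $\cO_F\to W$, and we write $i+n$ for
$\sigma^n\circ i$. The orbits $I_\fp$ of $\sigma$ correspond to the
primes $\fp$ of $F$ above $p$.

\subsection{Frobenius modulo $p^2$}

The bundle $H$ underlies a logarithmic Dieudonn\'e crystal; see
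\cite{BBM}, and \cite[\S4]{KT}, \cite[\S1.3]{MP} for the cusps. We need
the following properties. Let $\Phi$ be a local lifting of Frobenius to
the $p$-adic completion of $\overline B$, of the form $t\mapsto t^p$ near
a cusp $t=0$. It induces horizontal $\Phi$-semilinear maps
$\varphi\colon H_{i-1}\to H_i$. In local bases $e_i,f_i$ of $H_i$, with
$e_i$ generating $\omega_i$, they have the form
\begin{equation}\label{eq:frob}
  \varphi(e_{i-1})=p(\alpha_ie_i+\beta_if_i),\qquad
  \varphi(f_{i-1})=\gamma_ie_i+h_if_i,
\end{equation}
where $\alpha_ih_i-\beta_i\gamma_i$ is a unit. The maps for two liftings
are related by Taylor's formula.

Modulo $p$, the function $h_i$ is the partial Hasse invariant, a global
section of a line bundle of degree $pd_{i-1}-d_i$. It vanishes where the
image of $\varphi$ equals $\omega_i$, so a point is superspecial exactly
when all the $h_i$ vanish there. The image of $\varphi$ modulo $p$ is
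horizontal and $\omega_i$ is not, by (G1). Thus no $h_i$ vanishes
identically. In particular $pd_{i-1}\ge d_i$, and going round an orbit
shows that $d_i\ge0$. Since $\theta_i\ne0$ we also have $d_i\le\chi/2$.

\begin{Lem}\label{lem:Xi}
  For any $i,j$ the local expressions
  \[
    \Xi_{ij}=\beta_i\,\theta_{j-1}^p\,h_j-\beta_j\,\theta_{i-1}^p\,h_i
    \pmod p
  \]
  do not depend on $\Phi$. They define a section of a line bundle of
  degree
  \[
    p\chi-p(d_{i-1}+d_{j-1})-d_i-d_j
  \]
  on the special fibre of $\overline B$. If $Q_i\not\equiv Q_j$ modulo
  $p$ then $\Xi_{ij}\ne0$.
\end{Lem}

\begin{proof}
  Let $t$ be a local coordinate away from the cusps. If $\Phi^*t$ is
  changed by $pu$, then $\varphi(e_{i-1})$ changes by
  $pu\,\varphi(\nabla e_{i-1})$ modulo $p^2$. So $\beta_i$ changes by
  $u\theta_{i-1}^ph_i$ modulo $p$, and $\Xi_{ij}$ is unchanged. Locally,
  also at the cusps, $\beta_i$ is a section of
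  $\omega_{i-1}^{-p}\otimes(H_i/\omega_i)$, and $\theta_{i-1}^ph_i$ is a
  section of the same bundle twisted by $\Omega^1(\Sigma)^{p}$. This
  gives the degree.

  Suppose that $\Xi_{ij}=0$. On a dense open set we can then choose
  $\Phi$ so that $\beta_i\equiv\beta_j\equiv0$. Put
  $a=p^{-1}d(\Phi^*t)/dt$. For $l=i$ or $j$, the vector
  $e=p^{-1}\varphi(e_{l-1})$ generates $\omega_l$ modulo $p$. With
  $f=\varphi(\nabla e_{l-1})$, horizontality gives $\nabla e=af$ and
  $\nabla f\equiv0$. Here $a\not\equiv0$ because $\theta_l\not\equiv0$.
  Hence $\nabla^2e\equiv(a'/a)\nabla e$. This equation is the same for
  both values of $l$, so $Q_i\equiv Q_j$.
\end{proof}

\subsection{Canonical points}

Fix $\overline x\in B(\overline{\bf F}_p)$. Let $x_0\in B(W)$ be a lift,
chosen in $Z$ if the residue disc of $\overline x$ meets $Z$, and let
$t$ be a local coordinate at $x_0$. By (G1) we have
\[
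  \theta_i=t^{k_i-1}\cdot(\text{unit of }W[[t]]),\qquad 1\le k_i\le m .
\]
The fibres $M_i$ of $H_i$ at $x_0$ are the summands of the crystalline
$H^1$ of $A_{\overline x}$, with Frobenius
$\varphi\colon M_{i-1}\to M_i$. Parallel transport to $x_0$ takes the
Hodge line at $t$ to the line spanned by $e_i+\tau_i(t)f_i$, for a power
series $\tau_i$ with $\tau_i(0)=0$. If $Y$ is the matrix of this
transport then
\begin{equation}\label{eq:tau}
  \tau_i'=\theta_i\,\det Y/Y_{11}^2 .
\end{equation}
Here $Y(0)=1$, and the entries of $Y$ are series $\sum a_nt^n/n!$ with
$a_n\in W$.

Let $x$ be a point of the disc, defined over a finite extension of
$W[1/p]$. We call $x$ \emph{$\fp$-canonical} if the action of
$\cO_{F,\fp}$ on $A_x[\fp^\infty]$ extends to an \'etale quadratic
$\cO_{F,\fp}$-algebra $\mathcal E$, over which the Tate module is free
of rank one. Special points have potentially good reduction, so they do
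not reduce into $\Sigma$. As in the proof of Lemma~\ref{lem:useful},
those with $p\nmid\Delta(b)$ are $\fp$-canonical for every $\fp$ above
$p$.

\begin{Lem}\label{lem:can}
  Let $x$ be $\fp$-canonical, let $i\in I_\fp$, and put $\mu=v(t(x))$.
  \begin{itemize}
  \item[(a)] We have $\mu\ge1/k_i$. If $k_i=1$ then $x\in B(W)$.
  \item[(b)] If $x\ne x_0$ then $\tau_i$ converges for
    $v(t)>\mu/(p-1)$, and $|\tau_i'(t)|=|t|^{k_i-1}$ there.
  \item[(c)] We have $\tau_i(x)\in pW$. The lines
    $\ell_i=W(e_i+\tau_i(x)f_i)$ have complements $\ell_i'$ in $M_i$
    such that
    \[
      \bigl(\varphi(\ell_{i-1}),\,\varphi(\ell_{i-1}')\bigr)=
      \begin{cases}
        (p\ell_i,\ \ell_i')&\text{if }h_i(\overline x)\ne0,\\
        (p\ell_i',\ \ell_i)&\text{if }h_i(\overline x)=0.
      \end{cases}
    \]
  \end{itemize}
\end{Lem}

\begin{proof}
  The algebra $\mathcal E$ acts on
  ${\mathcal G}=A_{\overline x}[\fp^\infty]$. Frobenius permutes
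  transitively the eigenspaces belonging to each factor of $\mathcal E$,
  so each $M_i$ is the direct sum of two eigenlines. An
  $\mathcal E$-stable Hodge filtration is a sum of eigenlines, and so it
  lifts in exactly one way along any square-zero thickening. By
  Grothendieck-Messing theory \cite{Me}, the deformation ring of
  $({\mathcal G},{\mathcal E})$ is $W$.

  The deformation ring of $({\mathcal G},\cO_{F,\fp})$ is a power series
  ring over $W$. Choose its variables $T_\nu$ to vanish at $x_0$. Our
  family is given by series $T_\nu(t)\in tW[[t]]$, and we have just
  shown that $T_\nu(t(x))\in pW$. If the first unit coefficient of
  $T_\nu(t)$ occurs in degree $n$, this forces $n\mu\ge1$. Now
  $\theta_i\,dt$ is a $W[[t]]$-linear combination of the $dT_\nu$, so
  $n\le k_i$ for some $\nu$. If $n=1$ then $T_\nu(t)$ is invertible under
  composition. This proves (a).

  It also shows that $v(T_\nu(t))>1/(p-1)$ for all $\nu$ when
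  $v(t)>\mu/(p-1)$. The connection on $H_i$ is pulled back from the
  deformation space, where its Taylor series converges on this polydisc
  and differs from $1$ by entries of absolute value less than $1$. With
  \eqref{eq:tau} we get (b).

  At the $W$-point $(T_\nu(t(x)))$ the Taylor series gives the
  crystalline comparison isomorphism. So the transported Hodge line is
  one of the two eigenlines of $M_i$, and we take the other for
  $\ell_i'$. Frobenius maps eigenlines into eigenlines, and (c) follows
  from \eqref{eq:frob}.
\end{proof}

\begin{Lem}\label{lem:vanish}
  Suppose that the disc does not meet $Z$ and that
  $h_i(\overline x)h_j(\overline x)\ne0$. If the disc contains a point
  $x$ which is canonical at the primes of $i$ and of $j$, then
  $\Xi_{ij}(\overline x)=0$.
\end{Lem}

\begin{proof}
  By Lemma~\ref{lem:can}(a) we may take $x_0=x$. For the lifting
  $\Phi^*t=t^p$, the value of \eqref{eq:frob} at $x_0$ is the Frobenius
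  on the $M_i$. Lemma~\ref{lem:can}(c) gives $\beta_i(x)=\beta_j(x)=0$.
\end{proof}

\subsection{The counting strategy}

The previous lemmas limit the number of discs. Inside one disc we have
the following bound, proved in section~\ref{sec:discs}.

\begin{Lem}\label{lem:disc}
  Put $m_0=\max_ik_i$, and suppose that $p>4m_0$. If
  $h_i(\overline x)\ne0$ for some $i\in I_\fp$, then the disc contains
  at most $m_0^4$ points which are $\fp$-canonical.
\end{Lem}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
  A non-superspecial disc which does not meet $Z$ contains at most one
  of the points to be counted, by Lemma~\ref{lem:disc}. By (G2) and
  Lemma~\ref{lem:Xi} some $\Xi_{ij}$ is non-zero. If such a disc contains
  one of our points, then by Lemma~\ref{lem:vanish} its centre
  $\overline x$ is a zero of $\Xi_{ij}$ or of some $h_l$. The number of
  these zeros is at most
  \[
    p\chi+(p-1)\sum_ld_l\le p\chi+\tfrac12gp\chi .
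  \]
  For the discs which meet $Z$ we have $2\le m_0\le m$, and the sum of
  $m_0-1$ over them is at most $g\chi$. As $m_0^4\le2m^3(m_0-1)$, they
  contribute at most $2m^3g\chi$ points. By (G3) this is less than
  $\frac12gp\chi$.
\end{proof}

\subsection{Inside a disc: zeros of the Kodaira-Spencer map}
\label{sec:discs}

Fix a $\fp$-canonical point $x_1$ of the disc. For $i\in I_\fp$ its
complement $\ell_i'$ has a generator $u_ie_i+f_i$ with $u_i\in W$. In
the basis $e_i+\tau_i(x_1)f_i$, $u_ie_i+f_i$ of $M_i$, the transported
Hodge line has slope
\[
  z_i(t)=\frac{\tau_i(t)-\tau_i(x_1)}{1-u_i\tau_i(t)} .
\]
Suppose that $n\ge1$ is minimal with $\varphi^n(\ell_i)\subset\ell_{i+n}$.
By Lemma~\ref{lem:can}(c) this means either that $n=1$ and
$h_{i+1}(\overline x)\ne0$, or that $n\ge2$ and exactly the first and
the last of $h_{i+1},\ldots,h_{i+n}$ vanish at $\overline x$. In both
cases
\[
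  \varphi^n(\ell_i)=p\,\ell_{i+n},\qquad
  \varphi^n(\ell_i')=p^{n-1}\ell_{i+n}' .
\]
The condition on $n$ depends only on $\overline x$. So for every
$\fp$-canonical $x$ in the disc, $\varphi^n$ maps the $i$th Hodge line
of $x$ into the $(i+n)$th, and
\begin{equation}\label{eq:return}
  z_{i+n}(x)=u\,p^{n-2}\,\sigma^n(z_i(x))
\end{equation}
with $u\in W^\times$ independent of $x$.

\begin{proof}[Proof of Lemma~\ref{lem:disc}]
  We first choose $i\in I_\fp$ with $h_i(\overline x)\ne0$ such that
  \eqref{eq:return} holds with some $n\le3$. If two consecutive
  invariants $h_i,h_{i+1}$ are non-zero at $\overline x$, then $n=1$
  will do. Otherwise any $i$ with $h_i(\overline x)\ne0$ will do, since
  $h_{i+1}$ and one of $h_{i+2},h_{i+3}$ vanish at $\overline x$. Thus
  we have \eqref{eq:return} for both of the pairs $(i-1,1)$ and $(i,n)$.

  Suppose that $X$ is a finite set of more than $m_0^4$ $\fp$-canonical
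  points, with $x_1\in X$. Let $\pi$ be one of the numbers $t(x)$,
  $x\in X$, of least valuation $\mu$. Then $\mu\ge1/m_0$ by
  Lemma~\ref{lem:can}(a). Extend $\sigma$ to an isometry of the
  algebraic closure of $W[1/p]$. Let $\cO$ be the ring of integers of a
  finite extension containing $\sigma^j(t(x))$ for $x\in X$ and
  $0\le j\le3$.

  Let $l\in I_\fp$. By \eqref{eq:tau} we have
  \[
    \tau_l=\sum_{r\ge0}\frac{a_r}{r+k_l}\,t^{r+k_l},\qquad
    a_0\in W^\times,\quad v(a_r)\ge-v(r!).
  \]
  The $r$th coefficient has valuation at least $-v((r+k_l)!)$. This is
  $0$ if $r+k_l<p$. Otherwise $r>3m_0$, and it is at least
  $-(r+m_0)/(p-1)\ge-r/(3m_0)$. It follows that
  \[
    z_l(\pi y)=\pi^{k_l}Z_l(y),
  \]
  where $Z_l$ lies in the ring $\cO\langle y\rangle$ of restricted power
  series and reduces to a polynomial $ay^{k_l}+a'$ with $a\ne0$.

  Among the values $y=t(x)/\pi$, $x\in X$, there are two, $y\ne y'$,
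  such that $y$ is a unit and the reduction of $y'/y$ is not a root of
  unity of order between $2$ and $m_0$. Indeed, if no $y'$ works with
  $y=1$, then all the values are units, and two of them have the same
  reduction by the box principle. For such a pair the divided difference
  of every $Z_l$ is a unit. The corresponding points therefore satisfy
  \[
    v\bigl(z_l(x)-z_l(x')\bigr)=k_l\mu+v(y-y')\qquad(l\in I_\fp).
  \]
  Put $k=k_i$ and $\delta=1/\mu$. Comparison with \eqref{eq:return} gives
  \begin{equation}\label{eq:orders}
    k_{i-1}=k+\delta,\qquad k_{i+n}=k+(n-2)\delta .
  \end{equation}
  For $m_0=1$ this is already a contradiction.

  In general, for $x\in X$ put $y_j=\sigma^j(t(x)/\pi)$. Take
  \eqref{eq:return} for $(i-1,1)$, its images under
  $\sigma,\ldots,\sigma^{n-1}$, and \eqref{eq:return} for $(i,n)$. By
  \eqref{eq:orders} the powers of $\pi$ and $p$ cancel up to units. We
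  obtain $n+1$ equations in $\cO\langle y_0,\ldots,y_n\rangle$,
  independent of $x$, whose reductions are
  \[
    y_{j+1}^{k+\delta}=a_jy_j^k+a_j'\quad(0\le j<n),\qquad
    y_n^k=a_ny_0^{k+(n-2)\delta}+a_n'
  \]
  with all $a_j\ne0$. Suppose that the reduced system had a curve of
  solutions. At a place where one coordinate has a pole, all of them
  would have poles, and comparing the orders would give
  \[
    (1+\delta/k)^{-n}=1+(n-2)\delta/k .
  \]
  This is false for $n=1$, and also for $n\ge2$ since then the right
  side is at least $1$. So the reduced system defines a finite scheme,
  of length at most $m_0^{n+1}\le m_0^4$ by B\'ezout's theorem. By the
  complete form of Nakayama's lemma, the quotient of
  $\cO\langle y_0,\ldots,y_n\rangle$ by our equations is generated as an
  $\cO$-module by $m_0^4$ elements. Hence $\#X\le m_0^4$, a
  contradiction.
\end{proof}

\section{The Chebyshev families}
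\label{sec:cheb}

For \eqref{eq:cheb} we shall use a prime $p<q$ at which one of the
sections $\Xi_{ij}$ has no zeros outside the ramification points of a
cover. The role of Theorem~\ref{thm:main} is to supply such a prime
which does not divide the conductor of a given special point.

\subsection{The conductor}

The next lemma holds for any of our families. For special $b$ put
$R=E\cap\End(A_b)$.

\begin{Lem}\label{lem:cond}
  Let $r$ be the number of primes $p\ge5$, unramified in $F$, which
  divide $[\cO_E:R]$. Then $2^r\le8g^2[K(b):\Q]$.
\end{Lem}

\begin{proof}
  Regard $E$ as a subfield of its Galois closure $L\subset\C$. For
  $\gamma\in\Gal(L/\Q)$ put $\epsilon(\gamma)=1$ if
  $\gamma^{-1}|_E\in\Psi$, and $\epsilon(\gamma)=-1$ otherwise. The
  reflex norm from $L$ to $E$ is
  $N(u)=\prod_{\epsilon(\gamma)=1}\gamma u$. We claim that for each $p$
  as in the statement there is $u\in(\cO_L\otimes\Z_p)^\times$ with
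  $N(u)\notin R\otimes\Z_p$.

  We have $R\subset\cO_F+\fp\cO_E$ for some $\fp$ above $p$. Let $\fP$
  be a prime of $L$ above $\fp$, with decomposition group $G_\fP$ and
  residue degree $f$ over $\Q$. Its inertia group has order $e\le2$,
  because $L$ is generated by square roots over the Galois closure of
  $F$. Take $u$ equal to $1$ away from $\fP$. The $\fP$-component of
  $N(u)/\overline{N(u)}$ is
  \[
    \Pi=\prod_{\gamma\in G_\fP}\gamma(u)^{\epsilon(\gamma)},
  \]
  and it suffices to arrange that $\Pi\not\equiv1$ modulo $p$. If $\fp$
  is unramified in $E$ then $\epsilon$ is constant on the cosets of
  inertia. So $\Pi\equiv u^a$ modulo $\fP$, with $a=e\sum_{j<f}\pm p^j$.
  As $0<|a|<p^f-1$, we may take $u$ reducing to a primitive root. If
  $\fp$ ramifies in $E$, the generator of inertia changes the sign of
  $\epsilon$ and acts as $-1$ on $\fP/\fP^2$. For $u=1+y$ with
  $y\in\fP$ we get $\Pi\equiv1+2\sum\epsilon(\gamma)\gamma(y)$ modulo
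  $\fP^2$, the sum being over the cosets of inertia. On
  $\fP/\fP^2\simeq{\bf F}_{p^f}$ this sum is a non-zero polynomial of
  degree $p^{f-1}$, so it takes a non-zero value. This proves the claim.

  Write $A_b=\C^g/\Psi(\fa)$. The products $u$ of subsets of the $r$
  units just found give $2^r$ distinct lattices $N(u)\fa$. By the main
  theorem of complex multiplication \cite[Theorem 18.6]{Sh}, each gives
  a Galois conjugate of $A_b$ with its $\cO_F$-action. If two of these
  are isomorphic then the lattices differ by an element of $E^\times$.
  It is a unit, since they have the same $\cO_E$-span. Finally
  $\cO_F^\times$ fixes each lattice, and $[\cO_E^\times:\cO_F^\times]$
  is at most the number of roots of unity in $E$, which is at most
  $8g^2$.
\end{proof}

\subsection{The family}

Take $K=F=\Q(\cos(2\pi/q))$ and $\overline B={\bf P}_1$, and substitute
$\lambda=2+t^{-2q}$ in \eqref{eq:cheb}. With $X=t^2x$ and $Y=t^qy$ the
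fibre at $t=0$ becomes the smooth curve $Y^2=X^q+1$. Over $\Z[1/2q]$ the
critical points of $C_q$ are simple, and $g$ of them lie above each of
$\pm2$. So we obtain a family of stable curves over ${\bf P}_1$ over
$\Z[1/2q]$. Its singular fibres are irreducible with $g$ nodes, and lie
above
\[
  \Sigma=\{\infty\}\cup\{4t^{2q}=-1\}.
\]
Thus $\chi=2q-1$. Let $A$ be the relative Jacobian. The group
${\boldsymbol\mu}_{2q}$ of roots of unity acts on the family through
$t$, commuting with $\cO_F$.

With $x=w+w^{-1}$, the real multiplication is induced by
$w\mapsto\zeta^{\pm1}w$ for a primitive $q$th root of unity $\zeta$. For
$1\le a\le g$ the differential
\[
  \frac{w^a-w^{-a}}{w-w^{-1}}\,\frac{dx}y
  =t^{q-2a}(X^{a-1}+\cdots)\frac{dX}Y
\]
has eigenvalue $\zeta^a+\zeta^{-a}$. It generates the corresponding
$\omega_i$ away from $t=0$, and vanishes to order $q-2a$ at $t=0$. So
the degrees $d_i=q-2a$ are the odd numbers $1,3,\ldots,q-2$. At a prime
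$p\nmid2q$ they satisfy
\begin{equation}\label{eq:succ}
  d_{i+1}\equiv\pm p\,d_i\pmod{2q}.
\end{equation}

At a cusp the Kodaira-Spencer map is the monodromy pairing of the dual
graph \cite[III.8, III.9]{FC}. The nodes all have thickness $1$ at the
finite cusps and $2q$ at infinity. So no $\theta_i$ vanishes at a cusp,
even modulo a prime $p\nmid2q$. The divisor of $\theta_i$ is
${\boldsymbol\mu}_{2q}$-invariant of degree $2q-1-2d_i<2q$, and is
therefore supported at $t=0$. Thus $Z=\{0\}$, and at this point
\begin{equation}\label{eq:kQ}
  k_i=2(q-d_i),\qquad Q_i=\frac{1-k_i^2}{4t^2}+O(t^{-1}).
\end{equation}
The second formula holds because $r_1$ has residue $1-k_i$, and $r_0$
and $r_1$ have at most simple poles.

Hence the $Q_i$ are distinct, (G1) holds for every $p\ge5$ other than
$q$, and every $p>32q^3$ is good. By Theorem~\ref{thm:main} there are at
most $q^c$ special points. Each has degree at most $q^c$, so the number
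$r$ in Lemma~\ref{lem:cond} is $O(\log q)$.

\subsection{Proof of Corollary~\ref{cor:cheb}}

A parameter giving CM is algebraic, as the family is not isotrivial. Let
$b$ be a special point with $t(b)\ne0$, and let $q$ be large. The
interval $(q/4,q/2)$ contains $\gg q/\log q$ primes. So it contains a
prime $p$ with
\[
  p\nmid[\cO_E:R],\qquad p\nmid q-1,\qquad (p-1)\nmid(q-1),
\]
the last two conditions excluding only $O(1)$ primes. Fix a place above
$p$, and let $\overline b$ be the reduction of $b$.

We note first that \emph{if $h_l(\overline b)\ne0$ for some
$l\in I_\fp$, then $b$ is $\fp$-canonical}. For otherwise $\fp$ ramifies
in $E$. A uniformizer then acts on $M_l/pM_l$ as a non-zero nilpotent
operator, which has only one invariant line. Both the Hodge line and the
image of $\varphi$ are invariant, so $h_l(\overline b)=0$.

Choose an odd integer $d$ with $2q<pd<3q$. By \eqref{eq:succ} there are
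indices $i,j$ with
\[
  (d_{i-1},d_i)=(1,p),\qquad(d_{j-1},d_j)=(d,pd-2q).
\]
Then $h_i$ has degree $0$, so it vanishes nowhere, and $b$ is canonical
at the prime $\fp$ of $i$. Also $h_j$ has degree $2q$. At $t=0$ we have
$k_j^2-k_i^2\equiv32q^2$ modulo $p$, so $\Xi_{ij}\ne0$ by \eqref{eq:kQ}
and Lemma~\ref{lem:Xi}. Its degree is
\[
  p(2q-1-2d)+2q-2p .
\]
Both $\theta_{i-1}^p$ and $\theta_{j-1}^p$ vanish to order at least
$p(2q-1-2d)$ at $t=0$, so $\Xi_{ij}$ has fewer than $2q$ zeros
elsewhere. Its divisor is ${\boldsymbol\mu}_{2q}$-invariant. Therefore
$\Xi_{ij}$ has no zero outside $\{0,\infty\}$.

Suppose that $\overline b\ne0$. Lemma~\ref{lem:vanish} now forces
$h_j(\overline b)=0$. The same argument applies to the $2q$ points with
$\lambda=0$, whose order contains $\cO_F[\sqrt{-1}]$. Their reductions
are distinct, so they are all the zeros of $h_j$. Thus $b$ lies in the
same disc as one of these points. By Lemma~\ref{lem:disc} with $m_0=1$
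it equals that point, and $\lambda(b)=0$.

It remains to exclude $\overline b=0$. The point $x_0=0$ has CM by
$\Z[\zeta]$, so it is $\fp$-canonical. Take $x_1=x_0$ in
section~\ref{sec:discs}, and choose $f_l(x_0)\in\ell_l'$, so that
$z_l=\tau_l$. Put $\mu=v(t(b))$. Lemma~\ref{lem:can}(a) gives
$2q\mu\ge q/(q-p)>4/3$. The group ${\boldsymbol\mu}_{2q}$ preserves
$\ell_l$ and $\ell_l'$, so it acts on $\tau_l$ through a character.
With Lemma~\ref{lem:can}(b) we get, for $l=i-1$ and $l=i$,
\[
  \tau_l=\sum_{n\ge0}\frac{a_n}{k_l+2qn}\,t^{k_l+2qn},\qquad
  v(a_0)=0,\quad v(a_n)\ge-\frac{2qn\mu}{p-1}.
\]
Neither $k_{i-1}=2(q-1)$ nor $k_i=2(q-p)$ is divisible by $p$. For
$n\ge1$ we have $\frac12(k_l+2qn)<4(n+1)p<p^{n+1}$, so
$v(k_l+2qn)\le n$. At $b$, the valuation of the $n$th term thus exceeds
that of the term $n=0$ by at least
$n\bigl(\frac43\cdot\frac{p-2}{p-1}-1\bigr)>0$. Hence
$v(\tau_l(b))=k_l\mu$. Now \eqref{eq:return} for the pair $(i-1,1)$
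gives $(k_{i-1}-k_i)\mu=1$, and so
\[
  v(\tau_{i-1}(b))=\frac{q-1}{p-1}.
\]
This is an integer by Lemma~\ref{lem:can}(c), contrary to the choice of
$p$.

This proves the first assertion of Corollary~\ref{cor:cheb}. The second
follows by applying Corollary~\ref{cor:eff} to each prime $5\le q<q_0$.
\qed

\end{document}
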